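\documentclass[a4paper]{article}

\usepackage[utf8]{inputenc}
\usepackage{lmodern}
\usepackage[T1]{fontenc}
\usepackage{mathtools, amssymb, amsthm}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\p}{\partial}
\newcommand{\la}{\lambda}
\newcommand{\om}{\omega}
\newcommand{\N}{\mathcal{N}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\fra}{\mathfrak{a}}
\newcommand{\frb}{\mathfrak{b}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Ker}{Ker}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\begin{document}

\title{Calder\'on's problem and a Borg-type theorem with eigenvalue data only}
\author{Claude}
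\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $\Omega$ be a generic smooth bounded domain of $\R^d$, $d \ge 2$, with connected boundary. Consider symmetric elliptic operators with real bounded measurable coefficients which agree with the Laplacian near $\p\Omega$. We prove that the eigenvalues of the Dirichlet-to-Neumann (D-t-N) operator determine the D-t-N operator itself. Hence the Steklov spectrum alone determines a scalar conductivity equal to $1$ near the boundary (bounded measurable if $d=2$, Lipschitz if $d\ge3$). We also prove that on a generic simple Riemannian surface the Dirichlet spectrum of $-\Delta+q$ alone determines $q$ among all real continuous potentials with compact support in the interior. In both results the generic set does not depend on the unknown coefficients, and no symmetry or analyticity is assumed.
\end{abstract}

\section{Introduction}\label{sec0}

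Let $\Omega$ be a bounded smooth domain of $\R^d$, $d\ge2$. Let $a=\{a_{kj}=a_{jk},a_k,a_0\}$ be real bounded measurable functions on $\Omega$, with $(a_{kj})$ uniformly positive definite, and put
$$L_a:=-\sum_{k,j=1}^d\p_k(a_{kj}\p_j)+\sum_{k=1}^d\big(a_k\p_k-\p_k(a_k\,\cdot)\big)+a_0 .$$
We write $L_a^D$ for the realization with Dirichlet boundary conditions, and $L_a^\mu$ for the one with the Robin condition $\p_\nu u=\mu u$, $\mu\in\R$. Here $\p_\nu$ is the conormal derivative. For $\la\notin\sigma(L_a^D)$, the Dirichlet-to-Neumann (D-t-N) operator $\N_a(\la)$ sends the trace of a solution of $L_au=\la u$ to $\p_\nu u$. The eigenvalues of $\N_a(0)$ are the Steklov eigenvalues.

Calder\'on's problem is to recover the coefficients from the operator $\N_a(0)$. For scalar conductivities, uniqueness is due to Sylvester and Uhlmann \cite{SU} in the smooth case and to Caro and Rogers \cite{CR} in the Lipschitz case when $d\ge3$. In the plane, Astala and P\"aiv\"arinta \cite{AP} proved it for bounded measurable conductivities. Anisotropic conductivities are determined up to a change of variables: see Astala, Lassas and P\"aiv\"arinta \cite{ALP} for $d=2$, and the recent preprint \cite{OAI} for smooth coefficients and $d\ge3$. Knowing $\N_a(\la)$ for all $\la$ amounts to knowing the Dirichlet eigenvalues together with the normal derivatives of the eigenfunctions. Such data determine a potential (Nachman, Sylvester and Uhlmann \cite{NSU}) and a Riemannian manifold (Belishev and Kurylev \cite{BK}, see also \cite{KKL}).

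Behrndt and Rohleder \cite{BR} and Ouhabaz \cite{Ouh} studied a milder form of uniqueness. By \cite{Ouh}, if $\N_a(\la)=\N_b(\la)$ for all $\la$, then $L_a^D$ is unitarily equivalent to $L_b^D$, and $L_a^\mu$ to $L_b^\mu$ for every $\mu$. The coefficients may be measurable if $d=2$, and a Lipschitz condition is imposed if $d\ge3$. Since the resolvents are compact, the conclusion is that the eigenvalues are the same. One would like to know how much is lost in this conclusion. Do the eigenvalues, without any information on the eigenfunctions, determine the coefficients?

On an interval, two spectra determine a potential (Borg \cite{Bo}), and one spectrum suffices if the potential is known on half of the interval (Hochstadt and Lieberman \cite{HL}). In higher dimensions, positive answers have required special structure. Guillemin and Kazhdan \cite{GK} recover a smooth potential on a closed negatively curved surface with simple length spectrum. For the Steklov spectrum, Daud\'e, Kamran and Nicoleau \cite{DKN} treat warped products, where the unknown depends on one variable. Florentin \cite{Fl} recovers the boundary Taylor series of a conformal factor when the boundary is Anosov with simple length spectrum. In the other direction, Gordon, Herbrich and Webb \cite{GHW} construct non-isometric manifolds with the same Steklov spectrum and the same Robin spectra for all $\mu$. We know of no earlier result in which the Steklov spectrum determines a general interior perturbation. Such a perturbation changes the $n$-th eigenvalue by $O(n^{-\infty})$, so the usual asymptotic invariants do not detect it.

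We call $a$ \emph{admissible} if its coefficients are those of $-\Delta$ in some neighbourhood of $\p\Omega$. This neighbourhood may depend on $a$ and may be arbitrarily thin. Fix a bounded smooth domain $\Omega_0$ with connected boundary. The smooth embeddings of $\overline{\Omega_0}$ into $\R^d$ form a Baire space for the $C^\infty$ topology. A property holds for a \emph{generic domain} if it holds for the images of a residual, hence dense, set of embeddings. Our first result reads as follows.

\begin{theorem}\label{thmA}
Let $d\ge2$. For a generic domain $\Omega$, the following assertions hold for all admissible $a$ and $b$.\\
$i)$ Suppose that $0\notin\sigma(L_a^D)\cup\sigma(L_b^D)$. If the $n$-th eigenvalues of $\N_a(0)$ and $\N_b(0)$ agree for all large $n$, then $\N_a(0)=\N_b(0)$.\\
$ii)$ If $L_a^\mu$ and $L_b^\mu$ are unitarily equivalent for every $\mu\in\R$, then $\N_a(\la)=\N_b(\la)$ for all $\la\notin\sigma(L_a^D)\cup\sigma(L_b^D)$.
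\end{theorem}

Assertion $ii)$ is a converse of the theorem of \cite{Ouh} for data on the whole boundary. Together with the uniqueness theorems recalled above, Theorem \ref{thmA} gives the following.

\begin{corollary}\label{cor}
For a generic domain $\Omega$:\\
$i)$ The Steklov spectrum determines a uniformly positive scalar conductivity among those equal to $1$ near $\p\Omega$. The conductivities are bounded measurable if $d=2$ and Lipschitz if $d\ge3$.\\
$ii)$ The Steklov spectrum determines an admissible anisotropic conductivity up to a change of variables fixing $\p\Omega$. The conductivities are bounded measurable if $d=2$ and smooth if $d\ge3$. The case $d\ge3$ relies on \cite{OAI}.\\
$iii)$ Consider compact connected smooth Riemannian manifolds whose boundary has a neighbourhood isometric to a neighbourhood of $\p\Omega$ in $\overline\Omega$. Two of them with the same Robin eigenvalues and multiplicities for every $\mu$ are isometric.
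\end{corollary}

Our second result uses the Dirichlet operator only. A smooth metric on the closed disc $M$ is \emph{simple} if the boundary has positive geodesic curvature and there are neither trapped geodesics nor conjugate points. Simple metrics form an open set for the $C^\infty$ topology. This set contains the smooth convex planar domains with positively curved boundary.

\begin{theorem}\label{thmB}
There is a residual set of simple metrics $g$ on $M$ with the following property. Let $q$ and $q'$ be real continuous functions with compact support in the interior of $M$. If $-\Delta_g+q$ and $-\Delta_g+q'$ have the same Dirichlet spectrum, then $q=q'$.
\end{theorem}

This is a Hochstadt--Lieberman theorem in dimension two, with an arbitrarily thin neighbourhood of the boundary in place of half of the interval.

Genericity cannot be dropped from either theorem, since on a Euclidean ball a rotation of the coefficients preserves all the spectra. The proofs give no stability estimate and do not decide whether a prescribed domain or metric is good. We do not know whether Theorem \ref{thmB} holds in higher dimensions, or for the Euclidean metric on a generic convex domain.

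The two proofs have a common strategy. Certain eigenfunctions of high frequency are concentrated near the boundary. A very small oscillation of the geometry makes them leak into the interior, and the shape of the leak can be prescribed. The displacement of their eigenvalues then records one measurement of the interior. A generic geometry contains such oscillations at infinitely many scales. Encoding many experiments in a single one is familiar from single-measurement problems, see for example \cite{HLO}; here the geometry does the encoding. For Theorem \ref{thmA} all high Steklov eigenfunctions can be used at once, through a trace formula. For Theorem \ref{thmB} we use one whispering gallery mode at a time. The main difficulty is then to separate its eigenvalue from the others, which are far more sensitive to $q$.

Section \ref{sec1} collects what we need on the D-t-N operator, and Theorem \ref{thmA} is proved in Section \ref{sec2}. Whispering gallery modes are studied in Section \ref{sec3}, and Theorem \ref{thmB} is proved in Section \ref{sec4}. The last two sections do not depend on Sections \ref{sec1} and \ref{sec2}. Norms without a subscript are $L^2$ norms or operator norms on $L^2$.

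\section{The D-t-N operator}\label{sec1}

Throughout this section $\p\Omega$ is connected and $\la\le0$ is fixed. The form of $L_a$ on $W^{1,2}(\Omega)$ is
$$\fra(u,v)=\int_\Omega\sum_{k,j}a_{kj}\p_ku\,\overline{\p_jv}+\sum_ka_k(\p_ku\,\overline v+u\,\overline{\p_kv})+a_0u\overline v .$$
If $\la\notin\sigma(L_a^D)$, then $\N_a(\la)$ is the self-adjoint operator on $L^2(\p\Omega)$ associated with
$$\frb(\varphi,\varphi)=\fra(u,u)-\la\|u\|^2,$$
where $u$ solves $L_au=\la u$ and has trace $\varphi$. It is bounded below and has compact resolvent. The form $\frb$ extends holomorphically in $\la$ outside $\sigma(L_a^D)$, and
\begin{equation}\label{dual}
\dim\Ker(\mu-\N_a(\la))=\dim\Ker(\la-L_a^\mu).
\end{equation}
See \cite{Ouh}, Section 2 and Section 4, in particular Theorem 4.2. For an operator $T$ of this type, $\mu_1(T)\le\mu_2(T)\le\dots$ denote its eigenvalues, repeated according to multiplicity.\\

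\noindent\underline{{\it Interior perturbations.}}\\

Let $\N$ be the D-t-N operator of $-\Delta-\la$, and let $O$ be open with $\overline O\subset\Omega$. Define $P:L^2(\p\Omega)\to L^2(O)$ by restricting to $O$ the solution of $(-\Delta-\la)U=0$ with the given trace. Thus
$$P\varphi(x)=\int_{\p\Omega}p_x\varphi,\qquad p_x=-\p_\nu G(x,\cdot),$$
where $G$ is the Dirichlet Green function. The family $(p_x)_{x\in O}$ is bounded in $C^\infty(\p\Omega)$, so $P$ is Hilbert--Schmidt.

Let $\K(O)$ be the space of bounded self-adjoint operators on $L^2(O)$ which preserve real functions. For $k\in\K(O)$, the operator $P^*kP$ is of trace class and has a smooth real symmetric kernel.

\begin{lemma}\label{lem1}
Let $a$ be admissible and $\la\notin\sigma(L_a^D)$. If $O$ is large enough, then $\N_a(\la)=\N+P^*kP$ for some $k\in\K(O)$. The same holds for the D-t-N operator of a manifold as in Corollary \ref{cor} $iii)$.
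\end{lemma}

\begin{proof}
Take a smooth real cut-off $\zeta$ which equals $1$ near $\p\Omega$ and is supported where $L_a=-\Delta$. Let $U$ be as above, with trace $\varphi$, and put $F=-[\Delta,\zeta]U$. The solution for $L_a$ with trace $\varphi$ is $\zeta U-(L_a^D-\la)^{-1}F$. Hence
$$\frb(\varphi,\varphi)=\|\nabla(\zeta U)\|^2-\la\|\zeta U\|^2-\langle(L_a^D-\la)^{-1}F,F\rangle .$$
Subtract the same formula for the Laplacian. The difference is bounded by $C\|F\|^2$. If $\supp\nabla\zeta\subset O$, interior regularity gives $\|F\|\le C\|P\varphi\|$. The difference is therefore a bounded real symmetric form on the range of $P$, and this defines $k$. The argument is unchanged for manifolds.
\end{proof}

\begin{lemma}\label{lem2}
Let $k\in\K(O)$. If the kernel of $P^*kP$ vanishes on $\Gamma\times\Gamma$ for a non-empty open set $\Gamma\subset\p\Omega$, then $P^*kP=0$.
\end{lemma}

\begin{proof}
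Let $F\in L^2(O)$ be orthogonal to $P(L^2(\Gamma))$, and let $z$ solve $(-\Delta-\la)z=F$ with zero trace. Then $\p_\nu z=-P^*F$ vanishes on $\Gamma$. By unique continuation in a connected collar of $\p\Omega$, $z=0$ near $\p\Omega$, and so $P^*F=0$. This shows that $P(L^2(\Gamma))$ is dense in the range of $P$. The form of $k$ vanishes on the first space, hence on the second.
\end{proof}

\noindent\underline{{\it Transport along the boundary.}}\\

Let $\theta$ be smooth and real on an open set $\Gamma\subset\p\Omega$, with $|\nabla\theta|=1$. Denote by $\Theta_s$ the flow of $\nabla\theta$. The operator $\N$ is a classical pseudodifferential operator with principal symbol $|\xi|$, see \cite{LU}. Therefore, for $b\in C_c^\infty(\Gamma)$ and $\om\to\infty$,
\begin{equation}\label{wkb}
\N(e^{\pm i\om\theta}b)=e^{\pm i\om\theta}(\om b+D_\pm b)+O(\om^{-1}),\qquad D_\pm=\mp i\nabla\theta\cdot\nabla+c_\pm ,
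\end{equation}
where $c_\pm$ are smooth functions. The solution of $\p_sb_s=iD_\pm b_s$, $b_0=b$, has the form
$$U_s^\pm b=m_s^\pm\,(b\circ\Theta_{\pm s}),$$
with $m_s^\pm$ smooth and $m_0^\pm=1$.

A \emph{test} is a triple $(\theta,f,t)$, where $f\in C_c^\infty(\Gamma)$ is real, $t>0$, and $\Theta_s(\supp f)$ stays in $\Gamma$ for $|s|\le t$. To a test we attach the functional
\begin{equation}\label{Lam}
\Lambda(k):=\tfrac14\tr\big(kPf(U_t^++U_t^-)fP^*\big),\qquad k\in\K(O).
\end{equation}

\begin{lemma}\label{lem3}
If $P^*kP\ne0$, then $\Lambda(k)\neq0$ for some test.
\end{lemma}

\begin{proof}
Let $K(x,y)$ be the kernel of $P^*kP$. Then
\begin{equation}\label{Lam2}
4\Lambda(k)=\sum_\pm\int_{\p\Omega}K(\Theta_{\pm t}x,x)\,f(x)f(\Theta_{\pm t}x)\,m_t^\pm(x)\,dx .
\end{equation}
Let $4r$ be smaller than the injectivity radius of $\p\Omega$. We use the phases $\theta=\dist(z,\cdot)$ on $\{r<\theta<3r\}$, with $z\in\p\Omega$. By compactness there is $t_0<r/4$ such that $\Re m_t^\pm>0$ on $\{|\theta-2r|\le r/2\}$, for all $z$ and $0\le t\le t_0$.

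By Lemma \ref{lem2} and continuity, $K(x_0,y_0)\ne0$ for two points at a distance $t\in(0,t_0)$. Choose $z$ on the geodesic through them so that $\theta(x_0)=2r$ and $\Theta_tx_0=y_0$. Take $f\ge0$, positive at $x_0$ and $y_0$ and supported very close to these two points. Since $K$ is real and symmetric, the real parts of both integrals in \eqref{Lam2} have the sign of $K(x_0,y_0)$.
\end{proof}

\noindent\underline{{\it Oscillations of the boundary.}}\\

Fix a test and an integer $p\ge10$, and set
$$\delta=\om^{-p},\qquad V=\delta f\cos(\om\theta).$$
For large $\om$, let $\Omega_\om$ be the domain bounded by $\{x+V(x)\nu(x):x\in\p\Omega\}$. Then $\Omega_\om\to\Omega$ in $C^{p-1}$. We identify $L^2(\p\Omega_\om)$ unitarily with $L^2(\p\Omega)$, using this parametrization and the square root of its Jacobian. The objects attached to $\Omega_\om$ are denoted by $\N_\om$, $P_\om$ and $p_x^\om$.

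\begin{lemma}\label{lem4}
As $\om\to\infty$:\\
$i)$ $\|\N_\om-\N\|_{H^2\to L^2}=O(\om^{-3})$.\\
$ii)$ $\|(\N_\om-\N)\psi\|=O(\delta\om)$, uniformly for $\psi$ in bounded subsets of $C^\infty(\p\Omega)$.\\
$iii)$ $p_x^\om=p_x-\delta\om f\cos(\om\theta)\,p_x+O(\delta)$ in $L^2(\p\Omega)$, uniformly for $x\in O$.
\end{lemma}

\begin{proof}
Consider a general displacement $V$ near $0$ in $C^5(\p\Omega)$. Pull the equation back to $\Omega$ by a diffeomorphism which depends affinely on $V$ and is the identity near $\overline O$. By elliptic regularity, the D-t-N operator (from $H^2$ to $L^2$) and the Poisson kernel are $C^2$ functions of $V$; see \cite{He} for this method. For our $V$ we have $\|V\|_{C^5}=O(\delta\om^5)$. This gives $i)$, and it shows that the second-order remainders are $O(\delta^2\om^{10})=O(\delta)$.

It remains to compute the first variations, which are given by Hadamard's formulas. The variation of a solution $U$ with prescribed trace is a solution whose trace is $-V\p_\nu U$. The variation of $\nu$ is $-\nabla V$, and that of the Jacobian is $V$ times a smooth function. So the variation of $\N\psi$ has the form
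$$\N(V\psi_1)+X\cdot\nabla V+V\psi_2 ,$$
with $\psi_1,\psi_2,X$ bounded in $C^\infty$. This is $O(\delta\om)$, which proves $ii)$.

The Green function vanishes on the boundary. Hence the variation of $p_x$ is $-\N(Vp_x)+V\psi_x$, with $\psi_x$ bounded in $C^\infty$. Now $iii)$ follows from \eqref{wkb}.
\end{proof}

\section{Proof of the first main result}\label{sec2}

With the notation of Section \ref{sec1}, we can state the result in a form which no longer involves the coefficients.

\begin{theorem}\label{thmA2}
Fix $\la\le0$. For a generic domain $\Omega$, the following holds for every open $O$ with $\overline O\subset\Omega$ and all $k_0,k_1\in\K(O)$. If
$$\mu_n(\N+P^*k_0P)=\mu_n(\N+P^*k_1P)\quad\text{for all large }n,$$
then $P^*k_0P=P^*k_1P$.
\end{theorem}

The main step is a trace formula on $\Omega_\om$. Fix a smooth function $\chi$ on $\R$ with $\chi=0$ on $(-\infty,\frac12]$ and $\chi=1$ on $[\frac34,\infty)$. Given a test $(\theta,f,t)$, define $F_\om$ by
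$$F_\om(0)=0,\qquad F_\om'(\mu)=\chi(\mu/\om)\,e^{it(\mu-\om)} .$$

\begin{proposition}\label{protrace}
Let $T_j=\N_\om+P_\om^*k_jP_\om$ for $j=0,1$. Then
$$\frac1{(\delta\om)^2}\sum_n\big[F_\om(\mu_n(T_1))-F_\om(\mu_n(T_0))\big]\longrightarrow\Lambda(k_1-k_0)$$
as $\om\to\infty$, uniformly for $k_0,k_1$ in bounded subsets of $\K(O)$.
\end{proposition}

\begin{proof}
Put $k=k_1-k_0$, $k_s=k_0+sk$ and $T_s=\N_\om+P_\om^*k_sP_\om$. The eigenvalues $\mu_n(T_s)$ are Lipschitz in $s$. For almost every $s$ their derivatives are the diagonal entries of $P_\om^*kP_\om$ in a suitable orthonormal eigenbasis of $T_s$ (\cite{Ka}, Chapter VII). This operator is of trace class. So the sum converges absolutely and equals
\begin{equation}\label{HF}
\int_0^1\tr\big(kP_\om F_\om'(T_s)P_\om^*\big)\,ds .
\end{equation}
Write $T=T_s$, and let $E$ be the spectral projection of $T$ for $[\om/2,\infty)$. All the estimates below are uniform in $s$, $k_0$ and $k_1$.

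We first show that a fixed smooth function has a very small high-frequency part. Let $\psi$ range over a bounded subset of $C^\infty(\p\Omega)$. Then so does $\psi'=(\N+P^*k_sP)\psi$. By Lemma \ref{lem4}, $T\psi=\psi'+O(\delta\om)$, and hence
$$\|E\psi\|\le\frac2\om\|ET\psi\|\le\frac2\om\|E\psi'\|+C\delta .$$
After $p$ iterations we obtain $\|E\psi\|=O(\delta)$. We apply this to $\psi=p_x$ and use Lemma \ref{lem4} $iii)$. This gives, in Hilbert--Schmidt norm,
$$EP_\om^*=-\delta\om\,EY+O(\delta),\qquad Y:=f\cos(\om\theta)P^* .$$
Since $F'_\om(T)=EF'_\om(T)E$ is uniformly bounded, it follows that
\begin{equation}\label{red}
(\delta\om)^{-2}P_\om F_\om'(T)P_\om^*=Y^*F_\om'(T)Y+O(\om^{-1})
\end{equation}
in trace norm.

Next, \eqref{wkb} remains true with $T$ in place of $\N$. Indeed, $\N_\om-\N$ is controlled by Lemma \ref{lem4} $i)$. Also $P_\om(e^{\pm i\om\theta}b)=O(\om^{-1})$, by Lemma \ref{lem4} $iii)$ and integration by parts. In particular $(T-\om)(e^{\pm i\om\theta}b)=O(1)$, so $\chi(T/\om)$ changes $e^{\pm i\om\theta}b$ only by $O(\om^{-1})$. Duhamel's formula now yields, for $b=fp_x$,
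$$F_\om'(T)(e^{\pm i\om\theta}b)=e^{\pm i\om\theta}U_t^\pm b+O(\om^{-1}).$$
Consequently,
$$Y^*F_\om'(T)Y=\frac14\sum_\pm Pf\,(1+e^{\pm2i\om\theta})\,U_t^\pm fP^*+O(\om^{-1})$$
in trace norm. The multiplication operators $fe^{\pm2i\om\theta}$ tend weakly to $0$, and they stand between two fixed Hilbert--Schmidt operators. The corresponding terms therefore tend to $0$ in trace norm. We conclude by \eqref{HF}, \eqref{red} and \eqref{Lam}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmA2}]
We can enlarge $O$ and extend $k_j$ by zero. So it is enough to treat the countably many sets $O$ which are finite unions of rational balls.

Fix such an $O$ and an integer $m\ge1$. The ball of radius $2m$ in $\K(O)$ is compact and metrizable for the weak operator topology. Let $\mathcal W$ run through the closures of the members of a countable base of this ball. Denote by $X(O,m,\mathcal W)$ the set of domains $\Omega\supset\overline O$ for which there exist $k_0,k_1\in\K(O)$ with
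$$\|k_j\|\le m,\quad k_1-k_0\in\mathcal W,\quad \mu_n(\N+P^*k_0P)=\mu_n(\N+P^*k_1P)\ \text{ for } n\ge m .$$
The operator $P$ is compact and depends continuously on $\Omega$. By the min-max principle, each of these eigenvalues is jointly continuous in $\Omega$ and $k_j$. By compactness, $X(O,m,\mathcal W)$ is therefore closed in the open set $\{\Omega\supset\overline O\}$.

Let $Z(O,m,\mathcal W)$ consist of those $\Omega\in X(O,m,\mathcal W)$ which admit a test such that $\Lambda$ has no zero on $\mathcal W$. We claim that this set is nowhere dense.

Let $\Omega$ belong to it, and let $\mathcal V$ be an open neighbourhood of $\Omega$. The functional $\Lambda$ is continuous on the compact set $\mathcal W$, so $|\Lambda|\ge c>0$ there. Choose $p$ so large that $\Omega_\om\in\mathcal V$ for all large $\om$. Suppose that $\Omega_\om\in X(O,m,\mathcal W)$. For the corresponding $k_0,k_1$, the terms with $n\ge m$ in the sum of Proposition \ref{protrace} vanish. The other terms vanish for large $\om$, because their eigenvalues stay bounded and $F_\om=0$ on $(-\infty,\om/2]$. For large $\om$ this contradicts $|\Lambda|\ge c$. Hence $\mathcal V$ contains a non-empty open set disjoint from $X(O,m,\mathcal W)$, and the claim follows.

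Finally, suppose that the assertion of the theorem fails for $\Omega$, with some $O$, $k_0$ and $k_1$. By Lemma \ref{lem3}, $\Lambda(k_1-k_0)\ne0$ for some test. Thus $\Omega\in Z(O,m,\mathcal W)$ for $m$ large and a small $\mathcal W$ containing $k_1-k_0$. The exceptional domains lie in a countable union of nowhere dense sets.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmA} and Corollary \ref{cor}]
Intersect the residual sets given by Theorem \ref{thmA2} for all rational $\la\le0$.

$i)$ Apply Lemma \ref{lem1} and Theorem \ref{thmA2} with $\la=0$.

$ii)$ Let $\la\le0$ be rational and outside both Dirichlet spectra. By \eqref{dual}, $\N_a(\la)$ and $\N_b(\la)$ have the same eigenvalues with the same multiplicities. They are equal by Lemma \ref{lem1} and Theorem \ref{thmA2}. Holomorphy extends the equality to all $\la$.

Assertions $i)$ and $ii)$ of the corollary follow from Theorem \ref{thmA} $i)$. Indeed, in the stated classes the D-t-N operator determines the conductivity by \cite{AP,CR}, or determines it up to a change of variables by \cite{ALP,OAI}. For $iii)$, the proof of Theorem \ref{thmA} $ii)$ shows that the two manifolds have the same D-t-N operators at all frequencies. They are then isometric by \cite{BK,KKL}.
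\end{proof}

\section{Whispering gallery modes}\label{sec3}

From now on $g$ is a simple metric on $M$, and $M^\circ$ is the interior of $M$. We write $H=-\Delta_g$, both for the differential expression and for the Dirichlet operator, and $\la=\om^2$. We use three known facts.

\begin{itemize}
\item[(F1)] For large $\om$, $H$ has at most $C_0\om$ eigenvalues in $[\la-3\om,\la+3\om]$. This follows from Weyl's law with remainder $O(\om)$, see \cite{Ho}, Section 17.5.
\item[(F2)] There is $\varepsilon_0\in(0,1)$ such that $4\varepsilon_0\om\|v\|\le\|(H-\la)v\|$ for large $\om$ and all $v\in H^2(M)$ with compact support in $M^\circ$. This is the non-trapping estimate, see \cite{MSS}.
\item[(F3)] A function in $C_c(M^\circ)$ whose integrals over all maximal geodesics vanish is zero. Indeed, it is smooth by ellipticity of the normal operator, and then Mukhometov's theorem applies. See \cite{PSU}, Chapters 4 and 8.
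\end{itemize}
We put
$$\eta_0=\eta_0(g):=\frac{\varepsilon_0}{20C_0}.$$

Fix $\chi\in C_c^\infty(M^\circ)$ with $0\le\chi\le1$. A family of functions depending on $\om$ is \emph{moderate} if each of its $C^l$ norms is bounded by a power of $\om$. It is \emph{negligible} if its $L^2$ norm is $O(\om^{-N})$ for every $N$. By interpolation, a moderate negligible family is $O(\om^{-N})$ in every $C^l$. Bounds are always uniform in auxiliary parameters. An integer $p$ will be chosen later, and the exponents $C$ in bounds of the form $\om^C$ do not depend on it.

Near $\p M$ we use the arc length $s\in\R/\ell\mathbb Z$ and the distance $r$ to the boundary. Then $g=dr^2+J^2ds^2$, with $J=1-\kappa(s)r+O(r^2)$ and $\kappa>0$. Set
$$y=\om^{2/3}r,\qquad \mathcal S=\{0<y\le1\}.$$
Let $\zeta$ be a fixed smooth function of $y$ which is $0$ for $y\le\frac13$ and $1$ for $y\ge\frac23$, extended by $1$ to $M$.\\

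\noindent\underline{{\it The quasimodes.}}\\

The first lemma is the classical boundary layer construction, see \cite{BB}. We include the argument because we need the precise form of the modes.

\begin{lemma}\label{lemWG}
There are a sequence $\om\to\infty$ and a moderate family $u$, vanishing on $\p M$ and near $\supp\chi$, with the following properties.\\
$i)$ $(H-\la)u$ is negligible, and $\phi:=\Re u$ has norm $1$.\\
$ii)$ On $\mathcal S$, $u=yAe^{iS}$ with $A>0$ and $S$ real. The families $A$, $1/A$ and $\nabla S$ are moderate, and $\p_sS=\om(1+o(1))$.\\
$iii)$ For $\frac13\le y\le\frac23$ and locally in $s$, $\overline u/u=e^{-2i\om s}b$ with $|\p^\alpha b|\le C_\alpha\om^{2|\alpha|/3}$.
\end{lemma}

\begin{proof}
Let $h>0$ be small and $Y=r/h^2$. Let $b_0(s,\cdot)>0$ be the normalized Dirichlet ground state of $-\p_Y^2+2\kappa(s)Y$ on $(0,\infty)$. Denote its eigenvalue by $-2\beta'(s)$, with $\beta(0)=0$. We restrict $h$ to the sequence for which $h^{-3}\ell+h^{-1}\beta(\ell)\in2\pi\mathbb Z$.

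Conjugation of $H-h^{-6}$ by $\exp(ih^{-3}s+ih^{-1}\beta)$ gives a formal series $h^{-4}\sum_{j\ge0}h^j\mathcal L_j$. Its coefficients are polynomial in $Y$ and periodic in $s$, and
$$\mathcal L_0=-\p_Y^2+2\kappa Y+2\beta',\qquad\mathcal L_1=-2i\p_s .$$
We solve
$$\Big(\sum_{j\ge0}h^j\mathcal L_j-\sum_{j\ge2}h^j\la_j\Big)\sum_{j\ge0}h^jb_j=0$$
with constants $\la_j$, and with $b_j$ periodic in $s$, of Schwartz class in $Y$ and zero at $Y=0$.

The equation $\mathcal L_0b_1=2i\p_sb_0$ is solvable, because $\p_sb_0\perp b_0$. For $j\ge1$, the equation of order $j$ determines $b_j$ up to a term $c_j(s)b_0$. The solvability condition at order $j+1$ says that $2ic_j'+\la_{j+1}$ equals a known periodic function. A suitable choice of $\la_{j+1}$ makes $c_j$ periodic.

Now take asymptotic sums, cut off in a fixed thin collar of $\p M$, and normalize. We obtain a quasimode $u$ for a value $\la=h^{-6}+O(h^{-2})$. Since $H$ is symmetric, $\Im\la=O(h^\infty)$, and we replace $\la$ by its real part $\om^2$. Then $\om=h^{-3}+O(h)$. On $0<Y\le2$ we have $b_0\ge cY$. So the amplitude there is a constant multiple of $b_0(1+O(h))$, and this expansion can be differentiated in $(s,Y)$. Assertions $ii)$ and $iii)$ follow.
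\end{proof}

In the sequel $\om$ runs through this sequence. The function $q$ is real, smooth and supported in $\{\chi=1\}$, and $t\in[0,\varepsilon_0\om]$. The next lemma says that $\phi$ is essentially the only quasimode whose Wronskian with $\phi$ is very small.

\begin{lemma}\label{lemW}
For every $C_1$ there is $C_*$ such that the following holds for large $\om$. Let $\psi$ be real and vanish on $\p M$, with $\|\psi\|=1$, $\|\psi\|_{C^3}\le\om^{C_1}$ and $|\langle\psi,\phi\rangle|\le\frac12$. Then
$$\|(H-\la+q+t\chi)\psi\|+\|\phi\nabla\psi-\psi\nabla\phi\|\ge\om^{-C_*}.$$
\end{lemma}

\begin{proof}
Otherwise both terms are negligible along a subsequence. By interpolation, $\mathcal R:=\phi\nabla\psi-\psi\nabla\phi$ is then $O(\om^{-\infty})$ in $C^1$.

Fix $N$ and consider the region $\om^{-N}\le y\le1$. For fixed $r$, regard $Z=\psi/(yA)$ as a function of $S$. The $s$-component of $\mathcal R$ is $(yA)^2(\p_sS)\,e$, where
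$$e=Z'\cos S+Z\sin S .$$
So $e$ and $e'=(Z''+Z)\cos S$ are $O(\om^{-\infty})$. The Lipschitz constant of $Z''+Z$ is at most a power of $\om$. Hence $Z''+Z=O(\om^{-\infty})$, also near the zeros of $\cos S$. Therefore
$$Z=c(r)\cos S+c_1(r)\sin S+O(\om^{-\infty}),$$
and this can be differentiated once in $S$. Inserting it in $e$ shows that $c_1(r)=O(\om^{-\infty})$. Thus $\psi=c(r)\phi+O(\om^{-\infty})$.

Next we follow a curve on which $\cos S=1$. It is a graph over $r$, of length at most a power of $\om$. On it $\nabla(\psi/\phi)=\mathcal R/\phi^2=O(\om^{-\infty})$. So $c(r)=c+O(\om^{-\infty})$, where $c$ is the value at $y=1$, and $|c|\le\om^C$.

For $y\le\om^{-N}$, both $\psi$ and $c\phi$ are $O(\om^{C-N})$, with $C$ independent of $N$. Since $N$ is arbitrary, $\psi-c\phi=O(\om^{-\infty})$ on $\mathcal S$. By interpolation the same holds for its gradient.

Since $(q+t\chi)\phi=0$, it follows that $(H-\la+q+t\chi)(\zeta(\psi-c\phi))$ is negligible. We have $\|q+t\chi\|_\infty\le2\varepsilon_0\om$ for large $\om$, so (F2) shows that $\zeta(\psi-c\phi)$ is negligible. Hence $\psi-c\phi$ is negligible on $M$. This contradicts $\|\psi\|=1$ and $|\langle\psi,\phi\rangle|\le\frac12$.
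\end{proof}

\noindent\underline{{\it Separation from the rest of the spectrum.}}\\

We now perturb the operator so that the quasimode keeps its energy while the other eigenvalues near $\la$ move. For $0\le\tau\le1$ put
$$\phi_\tau=\phi+\tau\phi^3,\qquad V_\tau=\tau\,\frac{6|\nabla\phi|^2-2\la\phi^2}{1+\tau\phi^2}.$$
A direct computation shows that $(H-\la+V_\tau)\phi_\tau$ is negligible. Let $\Pi_\tau$ be the orthogonal projection onto $\phi_\tau$, and define
\begin{equation}\label{Att}
A_{t,\tau}=H-\la+q+t\chi+V_\tau+\Pi_\tau .
\end{equation}
The last term only serves to move the eigenvalue of the quasimode from $0$ to $1$.

\begin{lemma}\label{lemsep}
Let $p$ be large enough and $\tau_0=\om^{-p}$. For large $\om$, the following holds on a subset of $[0,\varepsilon_0\om]\times[\tau_0,2\tau_0]$ of relative measure at least $\frac34$.\\
$i)$ $A_{t,\tau}$ is invertible and $\|A_{t,\tau}^{-1}\|\le\tau_0^{-2}$.\\
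$ii)$ The operator $G=\chi^{1/2}A_{t,\tau}^{-1}\chi^{1/2}$ satisfies $\|G\|\le\eta_0^{-1}$. Moreover $G=G'+G''$, where $G'$ has Hilbert--Schmidt norm at most $\eta_0^{-1}$ and $\|G''\|\le(\varepsilon_0\om)^{-1}$.
\end{lemma}

\begin{proof}
Both parts are averaging arguments in the manner of Wegner \cite{We}.

$i)$ Fix $t$, and follow the analytic eigenvalue branches $\mu(\tau)$ of $A_{t,\tau}$. We have $\|\p_\tau A_{t,\tau}\|\le\om^C$. So a branch which meets $[-\tau_0^2,\tau_0^2]$ satisfies $|\mu|\le\tau_0\om^C$ on all of $[\tau_0,2\tau_0]$. By (F1) there are at most $C_0\om$ such branches.

Let $\psi$ be a real normalized eigenfunction on such a branch. Since $A_{t,\tau}\phi_\tau-\phi_\tau$ is negligible, $\langle\psi,\phi_\tau\rangle=O(\om^{-\infty})$. Hence
$$R:=(H-\la+q+t\chi)\psi=O(\tau_0\om^C).$$
Elliptic regularity gives $\|\psi\|_{C^3}\le\om^{C_1}$, with $C_1$ independent of $p$. If $p$ is large, Lemma \ref{lemW} yields $\|\phi\nabla\psi-\psi\nabla\phi\|\ge\frac12\om^{-C_*}$.

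Integration by parts gives the following identity of Picone type:
$$\int_M|\phi\nabla\psi-\psi\nabla\phi|^2=\int_M(3|\nabla\phi|^2-\la\phi^2)\psi^2+\int_M\phi^2\psi R+O(\om^{-\infty}).$$
The contribution of $\p_\tau\Pi_\tau$ to $\mu'(\tau)$ is $O(\om^{-\infty})$. Therefore, for $p$ large,
$$\mu'(\tau)=2\|\phi\nabla\psi-\psi\nabla\phi\|^2+O(\tau_0\om^C)\ge\tfrac14\om^{-2C_*}.$$
Each branch thus lies in $[-\tau_0^2,\tau_0^2]$ for a set of $\tau$ of measure at most $8\tau_0^2\om^{2C_*}$. If $p>2C_*+1$, assertion $i)$ fails on a set of relative measure $o(1)$.

$ii)$ Fix $\tau$ such that $A_{t,\tau}$ is invertible for some $t$. The other values of $\tau$ are already excluded by $i)$. Let $(t_m)$ be the real values of $t$ for which $A_{t,\tau}$ is not invertible, repeated according to the dimension of the kernel. They form a discrete set. By the Birman--Schwinger principle, the non-zero eigenvalues of the compact self-adjoint operator $G$ are the numbers $(t-t_m)^{-1}$.

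Write $T=\varepsilon_0\om$. The ordered eigenvalues of $A_{t,\tau}$ are non-decreasing in $t$, so each of them vanishes at most once. By (F1), at most $C_0\om$ of the $t_m$ lie in $[-T,2T]$. Hence $\dist(t,\{t_m\})\ge\eta_0$ outside a subset of $[0,T]$ of measure at most $2\eta_0C_0\om=T/10$. The integral of
$$\Sigma(t)=\sum_{t_m\in[-T,2T]}(t-t_m)^{-2}$$
over the remaining set is at most $2C_0\om/\eta_0=T/(10\eta_0^2)$. So $\Sigma(t)\le\eta_0^{-2}$ on at least four fifths of $[0,T]$. For these $t$ we let $G'$ be the part of $G$ associated with the $t_m\in[-T,2T]$.
\end{proof}

\noindent\underline{{\it Attaching a beam to the quasimode.}}\\

Extend $M$ to a slightly larger simple surface. Let $(\varrho,\vartheta)$ be geodesic polar coordinates centred at a point outside $M$, with area element $\mathcal J\,d\varrho\,d\vartheta$. Let $\beta(\vartheta)$ be real and smooth, with compact support in the set of directions whose geodesics meet $M^\circ$. The corresponding \emph{beam} is
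\begin{equation}\label{beam}
w=e^{i\om\varrho}\,\beta(\vartheta)\,\mathcal J^{-1/2}\exp\Big(-\frac{it}{2\om}\int_0^\varrho\chi(\varrho',\vartheta)\,d\varrho'\Big).
\end{equation}
Note that $|w|$ depends neither on $\om$ nor on $t$.

\begin{lemma}\label{lembeam}
There are real moderate families $V$ and $v$, vanishing near $\p M$, such that
$$(H-\la+t\chi)v+V\phi\ \text{ is negligible},\qquad v=\Re w+O(\om^{-1})\ \text{ on }\supp\chi .$$
\end{lemma}

\begin{proof}
The amplitude in \eqref{beam} solves the first transport equation of geometric optics, and $t/\om$ is bounded. Solving the higher transport equations, we find $\tilde w=w+O(\om^{-1})$ such that $(H-\la+t\chi)\tilde w$ is negligible on $M$.

Let $F=[H,\zeta]\tilde w$. It is supported where $\frac13\le y\le\frac23$, and there $1/u$ is moderate. Put $V=-2\Re(F/u)$. Then
$$V\phi=-\Re F-\Re(F\overline u/u).$$
By Lemma \ref{lemWG} $iii)$, $F\overline u/u$ is locally the product of $e^{i\om(\varrho-2s)}$ and an amplitude for which each derivative costs at most $\om^{2/3}$. The geodesics of the beam cross $\p M$ transversally, so $\p_s\varrho\le1-c$ on $\supp F$, with $c>0$. On this set, therefore,
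$$|\nabla(\varrho-2s)|^2-1=4(1-\p_s\varrho)+o(1)\ge c .$$
Conjugation of $H-\la$ by $e^{i\om(\varrho-2s)}$ gives multiplication by $\om^2(|\nabla(\varrho-2s)|^2-1)$, plus terms which are smaller by a factor $\om^{-1/3}$ on such amplitudes. Successive divisions and an asymptotic sum produce a moderate $z$, supported in $\supp F$, such that $(H-\la)z-F\overline u/u$ is negligible. We take $v=\Re(\zeta\tilde w+z)$.
\end{proof}

\section{Proof of the second main result}\label{sec4}

We write $\sigma(g,q)$ for the Dirichlet spectrum of $-\Delta_g+q$. Theorem \ref{thmB} will follow from the next proposition. It is essential that the number $\eta_0(g)$ does not depend on the potentials.

\begin{proposition}\label{prokey}
Let $g$ be simple and let $K\subset M^\circ$ be compact. Let $q_1,q_2$ be real, smooth and supported in $K$, and let $0<\eta\le\eta_0(g)/4$. Suppose that some maximal geodesic $\gamma$ satisfies
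\begin{equation}\label{sepq}
\Big|\int_\gamma(q_1-q_2)\Big|>4\eta\,\operatorname{length}(\gamma).
\end{equation}
Then every neighbourhood of $g$ contains a non-empty open set of metrics $g'$ such that $\sigma(g',q_1')\ne\sigma(g',q_2')$ for all real continuous $q_1',q_2'$ supported in $K$ with $\|q_j'-q_j\|_\infty\le\eta$.
\end{proposition}

\begin{proof}
Take $\chi=1$ on $K$, and put $Q=\max_j\|q_j\|_\infty$. Let $p$ be large, and set
$$\tau_0=\om^{-p},\qquad\delta=\tau_0^{10}.$$
For each large $\om$, choose $(t,\tau)$ such that Lemma \ref{lemsep} holds for both $q_1$ and $q_2$. Denote the corresponding operators by $A_j$ and $G_j=G_j'+G_j''$. All error terms below are uniform in $q_1'$ and $q_2'$.\\

\noindent{\it Step 1: choice of the beam.} Fix $\varepsilon>0$ with $2\varepsilon(Q+2\eta)\le\eta/4$, and an integer $I$ with $3Q/(\eta_0\sqrt I)\le\varepsilon$. Take $I$ distinct points outside $M$, all close to one point of the extension of $\gamma$. From each of them we issue a beam $w_i$ concentrated near $\gamma$. For a beam and a continuous $f$ we have
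$$\int_Mf|w|^2=\int\beta(\vartheta)^2\Big(\int_{\gamma_\vartheta}f\Big)\,d\vartheta ,$$
where $\gamma_\vartheta$ is the part in $M$ of the geodesic with direction $\vartheta$. By \eqref{sepq} we can therefore arrange that
$$\tfrac12\int_M|w_i|^2=1,\qquad\tfrac12\Big|\int_M(q_1-q_2)|w_i|^2\Big|\ge4\eta .$$

The gradients of the phases of two different beams agree only on the geodesic through their centres. Hence $\langle q_jw_i,q_jw_{i'}\rangle\to0$ for $i\ne i'$. The Gram matrix of $(q_jw_i)_{i\le I}$ thus has norm at most $2Q^2+o(1)$. The Hilbert--Schmidt bound in Lemma \ref{lemsep} gives
$$\sum_{i\le I}\sum_{j=1,2}\|G_j'q_jw_i\|^2\le4Q^2\eta_0^{-2}+o(1).$$
Let $w$ be the beam with the smallest contribution to this sum, and let $V,v$ be given by Lemma \ref{lembeam}. Put $\xi_j=\frac12\int_Mq_j|w|^2$. The operators $G_j$ preserve real functions, and $w^2$ tends weakly to $0$. So for large $\om$,
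\begin{equation}\label{choice}
\begin{gathered}
\|G_jq_jv\|\le\varepsilon,\qquad\|v\|_{L^2(K)}\le1+o(1),\\
\langle q_jv,v\rangle=\xi_j+o(1),\qquad|\xi_j|\le Q,\qquad|\xi_1-\xi_2|\ge4\eta .
\end{gathered}
\end{equation}

\noindent{\it Step 2: the new metric.} Set $\Phi=\phi+\delta v$, $\Psi=\Phi+\tau\Phi^3$, $W_0=t\chi+\delta V$ and
$$W=W_0+\tau\,\frac{6|\nabla\Phi|^2+2(W_0-\la)\Phi^2}{1+\tau\Phi^2}.$$
Expanding $\Delta_g(\Phi^3)$ gives the identity
$$(H-\la+W)\Psi=(1+3\tau\Phi^2)(H-\la+W_0)\Phi .$$
By Lemma \ref{lembeam}, $(H-\la+W_0)\Phi-\delta^2Vv$ is negligible. Hence
\begin{equation}\label{quasi}
(H-\la+W)\Psi=\delta^2e,\qquad\|e\|\le\om^C,\qquad \|W-t\chi-V_\tau\|_\infty\le\delta\om^C .
\end{equation}

We define $\tilde g=\rho g$, with $\rho=1-W/\la$. For any prescribed $l$ we have $\|\rho-1\|_{C^l}=O(\om^{-1})$, provided $p$ is large. So $\tilde g$ lies in the given neighbourhood of $g$ for large $\om$. In dimension two, $-\Delta_{\tilde g}=\rho^{-1}H$. Thus $\la+z\in\sigma(\tilde g,q_j')$ if and only if
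$$B:=H-\la+W+\rho q_j'-z\rho$$
is not invertible. We examine the values
\begin{equation}\label{window}
z=z_0+\delta^2\xi,\qquad z_0=\delta^2\frac{\langle e,\Psi\rangle}{\langle\rho\Psi,\Psi\rangle},\qquad|\xi|\le Q+3\eta .
\end{equation}
Note that $z_0$ depends neither on $j$ nor on $q_j'$, and that $\langle\rho\Psi,\Psi\rangle=1+o(1)$.\\

\noindent{\it Step 3: reduction to a scalar equation.} Write $\rho q_j'=q_j+f$. The function $f$ is supported in $K$, and $\|f\|_\infty\le\eta+o(1)\le\eta_0/2$. By Lemma \ref{lemsep} and the resolvent identity, $A_j+f$ has an inverse of norm $O(\tau_0^{-4})$, and
$$G^f:=\chi^{1/2}(A_j+f)^{-1}\chi^{1/2}=(1+G_jf)^{-1}G_j .$$
In particular, by \eqref{choice},
\begin{equation}\label{Gf}
\|G^f\|\le2/\eta_0,\qquad\|G^fq_jv\|\le2\varepsilon .
\end{equation}

Let $\Pi$ be the orthogonal projection onto $\Psi$. By \eqref{Att} and \eqref{quasi}, $B+\Pi$ differs from $A_j+f$ by $O(\delta\om^C)$ in norm. For $p$ large we have $\delta\om^C\tau_0^{-8}\to0$. So $B+\Pi$ is invertible, and its inverse $R$ satisfies
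$$\|R\|=O(\tau_0^{-4}),\qquad\|R-(A_j+f)^{-1}\|=o(1).$$
The rank one perturbation $B$ of $B+\Pi$ fails to be invertible exactly when $\langle R\Psi,\Psi\rangle=\|\Psi\|^2$. Since $R\Psi=\Psi-RB\Psi$, this condition reads
$$D_j(\xi):=\langle B\Psi,\Psi\rangle-\langle RB\Psi,B\Psi\rangle=0 .$$
The function $D_j$ is real and continuous.\\

\noindent{\it Step 4: location of the eigenvalue.} On $K$ we have $\phi=0$, so $\Psi=\delta v+O(\delta^3)$ there. Hence
$$B\Psi=\delta(q_j+f)v+(\delta^2e-z\rho\Psi)+O(\delta^3).$$
The middle term is $O(\delta^2\om^C)$. By \eqref{window}, its scalar product with $\Psi$ is $-\delta^2\xi\langle\rho\Psi,\Psi\rangle$. Consequently,
$$\delta^{-2}D_j(\xi)=\xi_j-\xi+\langle fv,v\rangle-\big\langle G^f(q_j+f)v,(q_j+f)v\big\rangle+o(1).$$
By \eqref{choice}, $|\langle fv,v\rangle|\le\eta+o(1)$. The operator $G^f$ is self-adjoint. So by \eqref{Gf} the next term is bounded by
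$$\frac{2\eta^2}{\eta_0}+2\varepsilon(Q+2\eta)+o(1)\le\frac34\eta+o(1).$$
We have proved that
$$\big|\delta^{-2}D_j(\xi)-(\xi_j-\xi)\big|\le\tfrac74\eta+o(1).$$

It follows that $D_j$ has a zero in the interval \eqref{window}, and that all its zeros there lie within $\frac74\eta+o(1)$ of $\xi_j$. Recall that $|\xi_1-\xi_2|\ge4\eta$. Thus, for large $\om$, the set $\sigma(\tilde g,q_1')$ contains a point below $\la+1$ whose distance from $\sigma(\tilde g,q_2')$ is at least $\delta^2\eta/4$.

Now fix $\om$. By the min-max principle, each eigenvalue depends continuously on the metric, uniformly over potentials bounded by $Q+\eta$. Only a bounded number of eigenvalues lie below $\la+2$. So the two spectra remain different for all $g'$ in a neighbourhood of $\tilde g$ which does not depend on $q_1'$ and $q_2'$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmB}]
Let $K$ run through a countable exhaustion of $M^\circ$ by compact sets. For each $K$, let $q_1$ and $q_2$ run through a countable set which is uniformly dense among the real smooth functions supported in $K$. Let $\eta$ run through the positive rationals.

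Denote by $Z(K,q_1,q_2,\eta)$ the set of simple metrics $g$ which satisfy the following three conditions:
\begin{itemize}
\item $\eta\le\eta_0(g)/4$;
\item \eqref{sepq} holds for some maximal geodesic of $g$;
\item $\sigma(g,q_1')=\sigma(g,q_2')$ for some $q_1',q_2'$ as in Proposition \ref{prokey}.
\end{itemize}
By Proposition \ref{prokey}, an open set which meets $Z(K,q_1,q_2,\eta)$ contains a non-empty open set on which the third condition fails. Each of these countably many sets is therefore nowhere dense.

Suppose that $\sigma(g,q)=\sigma(g,q')$ with $q\ne q'$. Choose $K$ whose interior contains both supports. By (F3) there is a maximal geodesic $\gamma$ with $\int_\gamma(q-q')\ne0$. Take a rational $\eta\le\eta_0(g)/4$ such that
$$\Big|\int_\gamma(q-q')\Big|>6\eta\operatorname{length}(\gamma).$$
Then take $q_1$ and $q_2$ with $\|q-q_1\|_\infty\le\eta$ and $\|q'-q_2\|_\infty\le\eta$. We see that $g\in Z(K,q_1,q_2,\eta)$. The conclusion of the theorem thus holds outside a countable union of nowhere dense sets.
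\end{proof}

\end{document}
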